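\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bfg}{\mathbf{G}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ext}{ext}

\begin{document}

\title{A Ramsey theorem for targets of linear size in random (hyper-)graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of R\"odl and Ruci\'nski, the random graph $\bfg(N,p)$ is Ramsey for a fixed graph $H$ once $p\ge CN^{-1/m_2(H)}$. We show that the same density suffices for bounded degree graphs with as many as $cN$ vertices, provided $p\ge CN^{-1}\log N$. One colour class contains all these graphs at once, and the analogous statement holds for hypergraphs. This proves a conjecture of Conlon. As an application, $n$-vertex graphs of maximum degree $\Delta$ have size-Ramsey number at most $n^{2-2/\Delta+o(1)}$. A single host works for all of them, and for such a host the exponent is optimal. We also determine the threshold for almost spanning universality. The main tool is a Janson-type inequality for graphs of linear size.
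\end{abstract}

\maketitle

\section{Introduction}

We discuss graphs first and turn to hypergraphs in Section~\ref{sec:hyper}. Write $G\to(H)_r$ if each $r$-colouring of the edges of $G$ has a monochromatic copy of $H$. Ramsey's theorem gives $K_N\to(H)_r$ for large $N$. Chv\'atal, R\"odl, Szemer\'edi and Trotter~\cite{CRST} showed that, when $H$ has bounded degree, $N$ need only be linear in $v(H)$. Their proof gives a stronger property.

\begin{definition}[Partition universality]
A graph is \emph{universal} for a family $\cF$ if it contains a copy of every member of $\cF$. It is \emph{$r$-partition universal} for $\cF$ if every $r$-colouring of its edges has a colour class that is universal for $\cF$.
\end{definition}

Let $\cH(n,\Delta)$ be the family of graphs with at most $n$ vertices and maximum degree at most $\Delta$. Then $K_N$ is $r$-partition universal for $\cH(cN,\Delta)$, for some $c=c(\Delta,r)>0$. We determine when a random graph inherits this property.

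\subsection{Sparse Ramsey theory and random graphs}

For a fixed target, the answer depends on the following parameter.

\begin{definition}[Maximum $2$-density]
For a graph $H$ on at least three vertices, let
\[
m_2(H):=\max\Big\{\frac{e(J)-1}{v(J)-2}: J\subseteq H,\ v(J)>2\Big\}.
\]
\end{definition}

\begin{theorem}[R\"odl--Ruci\'nski~\cite{RR93,RR95}]\label{thm:RR}
Let $r\ge2$ and let $H$ be a fixed graph containing a cycle. There are $c,C>0$ such that the probability that $\bfg(N,p)\to(H)_r$ tends to $0$ if $p\le cN^{-1/m_2(H)}$, and to $1$ if $p\ge CN^{-1/m_2(H)}$.
\end{theorem}

Nenadov and Steger~\cite{NS} reproved the $1$-statement with hypergraph containers. Alvarado, Kohayakawa, Morris and Mota~\cite{AKMM} developed this approach to find canonically coloured copies of $H$ in colourings from bounded lists, both in random subgraphs of locally dense graphs and in random hypergraphs. Kam\v{c}ev and Schacht~\cite{KS} treated unrestricted colourings when $H$ is a clique.

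We start from the scheme of~\cite{AKMM} and remove a restriction common to all these results, namely that $H$ is fixed. We work with boundedly many colours, because the canonical Ramsey numbers of bounded degree graphs can be exponential~\cite{GMSW}. There is thus no canonical theorem for general targets of linear size to transfer.

\subsection{Targets of linear size}

Kohayakawa, R\"odl, Schacht and Szemer\'edi~\cite{KRSS} proved that, asymptotically almost surely (a.a.s.), $\bfg(N,p)$ is $r$-partition universal for $\cH(cN,\Delta)$ when $p\ge C(\log N/N)^{1/\Delta}$. Allen and B\"ottcher~\cite{AB} lowered this to $N^{-1/(\Delta-1)+o(1)}$ for $\Delta\ge4$. Theorem~\ref{thm:RR}, applied to $K_{\Delta+1}$, shows that $p$ must be at least of order $N^{-2/(\Delta+2)}$.

Conlon~\cite[Section~2]{Conlon}, following discussions in~\cite{AB,CNT}, conjectured that $p\ge CN^{-2/(\Delta+2)}$ is enough. This was known for $\Delta=3$ by work of Conlon, Nenadov and Truji\'c~\cite{CNT}, and up to a factor $N^{o(1)}$ for $\Delta=4$ by~\cite{AB}. Our main theorem proves the conjecture, in a form that is sensitive to the $2$-density of the target.

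\begin{theorem}\label{thm:main}
For all $\Delta,r\ge2$ there are $c,C>0$ such that the following holds. If $m=m(N)\ge1$ and
\[
p\ge C\max\{N^{-1/m},\,N^{-1}\log N\},
\]
then a.a.s.\ $\bfg(N,p)$ is $r$-partition universal for $\{H\in\cH(cN,\Delta):m_2(H)\le m\}$.

In particular, if $p\ge CN^{-2/(\Delta+2)}$, then a.a.s.\ $\bfg(N,p)$ is $r$-partition universal for $\cH(cN,\Delta)$.
\end{theorem}

The last assertion follows since a graph $J$ of maximum degree at most $\Delta$ has at most $\min\{\binom{v(J)}2,\Delta v(J)/2\}$ edges, which gives $m_2(H)\le(\Delta+2)/2$.

The exponent $1/m_2(H)$ is also optimal for each individual sequence $H=H(N)$ of graphs containing a cycle. Indeed, let $J\subseteq H$ attain $m_2(H)$ and let $p\le N^{-1/m_2(H)-\eps}$. If $e(J)>3/\eps$, then the expected number of copies of $J$ is at most $N^{2-\eps e(J)}\le N^{-1}$. Otherwise $J$ is one of finitely many graphs containing a cycle, and Theorem~\ref{thm:RR} applies. In both cases a.a.s.\ $\bfg(N,p)\not\to(H)_r$.

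\subsection{An application to size-Ramsey numbers}

The \emph{size-Ramsey number} of $H$ is the least number of edges in a graph $G$ with $G\to(H)_r$. For $H\in\cH(n,\Delta)$, the results above gave the upper bounds $n^{2-1/\Delta+o(1)}$ and, for $\Delta\ge4$, $n^{2-1/(\Delta-1)+o(1)}$. Dragani\'c and Petrova~\cite{DP} obtained $n^{3/2+o(1)}$ for $\Delta=3$, and passing the exponent $3/2$ is raised as a first hurdle in~\cite{Conlon}. Theorem~\ref{thm:main} yields $O(n^{2-2/(\Delta+2)})$. Its hypergraph version gives more.

\begin{theorem}\label{thm:size}
For all $\Delta,r\ge2$ and $\eps>0$, there is a graph with $O(n)$ vertices and $O(n^{2-2/\Delta+\eps})$ edges that is $r$-partition universal for $\cH(n,\Delta)$.
\end{theorem}

Every graph that is merely universal for $\cH(n,\Delta)$ has $\Omega(n^{2-2/\Delta})$ edges~\cite{ACKRRS}. The least size of a partition universal graph is therefore $n^{2-2/\Delta+o(1)}$. In particular, cubic graphs have size-Ramsey number at most $n^{4/3+o(1)}$. We do not claim optimality for the size-Ramsey numbers of individual graphs, where the known lower bounds~\cite{RSz,Tik} are of the form $n^{1+o(1)}$.

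\subsection{An application to universality}

Our method gives a new result even without colours. Conlon, Ferber, Nenadov and \v{S}kori\'c~\cite{CFNS} showed that, for $\Delta\ge3$, the random graph is a.a.s.\ universal for $\cH((1-\eps)N,\Delta)$ when $p=\omega(N^{-1/(\Delta-1)}\log^5N)$. We find the threshold.

\begin{theorem}\label{thm:universal}
For all $\Delta\ge2$ and $\eps\in(0,1)$ there is $C$ such that, if $p\ge CN^{-2/(\Delta+1)}$, then a.a.s.\ $\bfg(N,p)$ is universal for $\cH((1-\eps)N,\Delta)$.
\end{theorem}

This is best possible: if $p=o(N^{-2/(\Delta+1)})$, then a.a.s.\ there are only $o(N)$ copies of $K_{\Delta+1}$.

\subsection{Hypergraphs}\label{sec:hyper}

We call $k$-uniform hypergraphs \emph{$k$-graphs}, and write $K_t^{(k)}$ for the complete one and $\bfg^{(k)}(N,p)$ for the binomial random one. Let $\cH_k(n,\Delta,m)$ consist of the $k$-graphs $H$ with at most $n$ vertices, each lying in at most $\Delta$ edges, such that
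\begin{equation}\label{eq:density}
e(J)-1\le m(v(J)-k)\qquad\text{for every $J\subseteq H$ with $e(J)\ge1$.}
\end{equation}
Condition~\eqref{eq:density} says that the maximum $k$-density $m_k(H)$ is at most $m$. Set
\[
\hat p_k(N,m):=\max\{N^{-1/m},\,N^{1-k}\log N\}.
\]
A $k$-graph is \emph{strongly $t$-colourable} if its vertices can be $t$-coloured with no colour repeated in an edge. Let $\pi_k(t)$ be the Tur\'an density of $K_t^{(k)}$, so that $\pi_k(k)=0$ and $\pi_2(t)=1-1/(t-1)$.

\begin{theorem}\label{thm:hyper}
For all integers $t\ge k\ge2$ and $\Delta,r\ge1$ and every $\gamma>0$, there are $c,C>0$ such that the following holds. If $m=m(N)>0$ and $p\ge C\hat p_k(N,m)$, then a.a.s.\ $\bfg\sim\bfg^{(k)}(N,p)$ has both of the following properties.
\begin{enumerate}[(a)]
\item $\bfg$ is $r$-partition universal for $\cH_k(cN,\Delta,m)$.
\item Every subgraph of $\bfg$ with at least $(\pi_k(t)+\gamma)p\binom Nk$ edges contains all strongly $t$-colourable members of $\cH_k(cN,\Delta,m)$.
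\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is the case $k=2$ of part~(a).

\subsection{Related work}

For fixed $H$, the Ramsey and Tur\'an statements in Theorem~\ref{thm:hyper} go back to Friedgut, R\"odl and Schacht~\cite{FRS}, Conlon and Gowers~\cite{CG} and Schacht~\cite{Sch}. For a single large graph $H$ and no colouring, containment at comparable densities follows from the theorems of Riordan~\cite{Rio} and of Frankston, Kahn, Narayanan and Park~\cite{FKNP}. Those results do not give the very small failure probabilities needed here.

Our main tool, Theorem~\ref{thm:janson}, extends an inequality of Janson, \L uczak and Ruci\'nski~\cite{JLR} from fixed graphs to graphs of linear size. Adding the edges of $H$ one at a time, with a second moment estimate at each step, is an idea of R\"odl and Ruci\'nski~\cite{RR95}. We organise the induction as in the proof of the Lov\'asz local lemma. We also use a container lemma of Campos and Samotij~\cite{CS} and the dependent random choice argument of Conlon, Fox and Sudakov~\cite{CFS}, and we prove the versions that we need. Hosts made of small cliques, as in our proof of Theorem~\ref{thm:size}, were used in~\cite{DP}.

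\subsection{Organisation and conventions}

Section~\ref{sec:prelims} contains our two preliminary tools. In Section~\ref{sec:outline} we outline the argument and state two more general theorems. These are proved in Section~\ref{sec:proof}, where we also deduce Theorem~\ref{thm:hyper}. Theorems~\ref{thm:size} and~\ref{thm:universal} are proved in Section~\ref{sec:apps}. Logarithms are natural, and we omit inessential rounding.

\section{Preliminaries}\label{sec:prelims}

We often identify a $k$-graph with its edge set. For a set $A$ of edges, $V(A)$ is the set of vertices they cover and $v(A)=|V(A)|$. We write $A+a$ for $A\cup\{a\}$. The random subset of a finite set $\Omega$ containing each element independently with probability $p$ is denoted by $\Omega_p$. For a $k$-graph $\Gamma$, this defines the random spanning subgraph $\Gamma_p$.

Two vertices of a $k$-graph $H$ are \emph{neighbours} if they lie in a common edge. Distances and connectivity refer to this relation. For $T\subseteq V(H)$, let $B_\rho(T)$ be the set of vertices at distance at most $\rho$ from $T$. If $H$ has maximum degree at most $\Delta$, then $|B_\rho(T)|\le(k\Delta)^\rho|T|$. An \emph{embedding} of $H$ in $\Gamma$ is an injection $V(H)\to V(\Gamma)$ that maps edges to edges.

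We use Chernoff's inequality in the following form. If $X$ is binomial, $\EE X\le\lambda$ and $0<\alpha\le1$, then
\begin{equation}\label{eq:chernoff}
\Pr[X\ge\EE X+\alpha\lambda/2],\ \Pr[X\le\EE X-\alpha\lambda/2]\ \le\ \exp(-\alpha^2\lambda/10).
\end{equation}

\subsection{The method of containers}

The constants in the original container theorems~\cite{BMS,ST} depend on the uniformity, which for us is linear in $N$. The following lemma, essentially due to Campos and Samotij~\cite{CS}, has no such dependence.

\begin{lemma}[Containers]\label{lem:containers}
Let $\Omega$ be a finite set and let $\cD\subseteq2^\Omega$ be closed under taking subsets. Let $0<q\le1/2$ and $0<\eta<1$. There are maps $\sigma:\cD\to\cD$ and $\Lambda:\cD\to2^\Omega$ such that
\begin{enumerate}[(a)]
\item $\sigma(I)\subseteq I\subseteq\Lambda(\sigma(I))$ and $|\sigma(I)|\le2q|\Omega|/\eta$ for every $I\in\cD$;
\item $\Pr[\Lambda(S)_q\in\cD]\ge\exp(-2\eta q|\Omega|)$ for every $S\in\cD$.
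\end{enumerate}
\end{lemma}

\begin{proof}
Put $g(S)=\Pr[S\cup\Omega_q\in\cD]$. For $S\in\cD$ we have $g(S)\ge(1-q)^{|\Omega|}\ge\exp(-2q|\Omega|)$. Define
\[
\Lambda(S)=\{x\in\Omega:g(S+x)\ge(1-\eta)g(S)\},
\]
and let $\sigma(I)$ be a set $S\subseteq I$ that minimises $g(S)(1-\eta)^{-|S|}$. Comparing $S$ with $S+x$ for $x\in I\setminus S$ gives $I\subseteq\Lambda(S)$. Comparing it with $\emptyset$ gives $g(S)\le\exp(-\eta|S|)$. This proves~(a).

For~(b), let $X$ be distributed as $\Omega_q$ conditioned on $S\cup\Omega_q\in\cD$. Order $\Lambda=\Lambda(S)$, and for $x\in\Lambda$ let $a_x$ be the conditional probability that $x\in X$, given which earlier elements lie in $X$. Given the status of all other elements, this probability is $0$ or $q$, so $a_x\le q$. Also $\EE a_x=q\,g(S+x)/g(S)\ge(1-\eta)q$.

The relative entropy of a Bernoulli($a$) variable with respect to a Bernoulli($q$) variable is convex in $a$. It vanishes at $a=q$ and is at most $2q$ at $a=0$, so it is at most $2(q-a)$ for $a\le q$. By the chain rule, the relative entropy of $X\cap\Lambda$ with respect to $\Lambda_q$ is at most $2\eta q|\Omega|$. Since $X\cap\Lambda$ always lies in $\cD$, this relative entropy is at least $-\log\Pr[\Lambda_q\in\cD]$.
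\end{proof}

\subsection{Hypergraphs with many cliques}

We need random embeddings into a dense host that stay well distributed when the distant part of the embedding is revealed. This strengthens the vertex-spread property of Pham, Sah, Sawhney and Simkin~\cite{PSSS}.

\begin{definition}[Locally spread embeddings]
Let $Q\ge1$ and let $\rho\ge0$ be an integer. A random embedding $\phi$ of $H$ in an $N$-vertex $k$-graph $\Gamma$ is \emph{$(Q,\rho)$-locally spread} if
\begin{equation}\label{eq:spread}
\Pr\big[\phi|_T=\xi\ \big|\ \phi|_{V(H)\setminus B_\rho(T)}\big]\le(Q/N)^{|T|}
\end{equation}
almost surely, for every $T\subseteq V(H)$ and every map $\xi:T\to V(\Gamma)$.
\end{definition}

For example, if $v(H)\le(1-\eps)N$, then a uniformly random embedding of $H$ in $K_N^{(k)}$ is $(1/\eps,0)$-locally spread.

\begin{lemma}\label{lem:dense}
For all integers $t\ge k\ge2$ and $\Delta\ge1$ and every $\alpha\in(0,1)$, there are $c_0>0$, $Q$ and $\rho$ such that the following holds. Let $\Gamma$ be an $N$-vertex $k$-graph with at least $\alpha N^t$ copies of $K_t^{(k)}$. Then every strongly $t$-colourable $k$-graph $H$ with maximum degree at most $\Delta$ and at most $c_0N$ vertices has a $(Q,\rho)$-locally spread embedding in $\Gamma$.
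\end{lemma}

\begin{proof}
Put $V=V(\Gamma)$ and $b=t\Delta$. Fix a strong $t$-colouring of $H$, and enlarge each edge by $t-k$ new vertices of degree one that carry the missing colours. This gives a $t$-partite $t$-graph $H^*$ with classes $U_1,\dots,U_t$, maximum degree at most $\Delta$ and at most $b\,v(H)$ vertices. We write its edges as tuples in $U_1\times\dots\times U_t$.

Let $\cK_t\subseteq V^t$ be the set of $t$-tuples of distinct vertices that span a clique in $\Gamma$. Distances between vertices of $H$ are the same in $H$ and in $H^*$. It is therefore enough to find a random injection $V(H^*)\to V$ that maps all edges into $\cK_t$ and satisfies~\eqref{eq:spread} for $H^*$.

\smallskip
\emph{Step 1: dependent random choice.}
Put $\alpha_t=\alpha$ and $\alpha_{i-1}=\alpha_i^{b+2}/2$. Let $M=(b^t+1)^\Delta$, and choose $\beta>0$ with $M\beta<\alpha_0$ and $\beta<(2b)^{-b}$. For $i=t,\dots,1$, we use $\cK_i\subseteq V^i$ to construct $\cK_{i-1}\subseteq V^{i-1}$ with $|\cK_{i-1}|\ge\alpha_{i-1}N^{i-1}$. In particular, $\cK_0$ will consist of the empty tuple.

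For $x\in V^{i-1}$, let $\ext_i(x)=\{y\in V:(x,y)\in\cK_i\}$. Suppose that $|W|\le b$ and that $L\subseteq W^{i-1}$ has at most $\Delta$ elements. A map $\xi:W\to V$ is \emph{dangerous} for $L$ if
\[
\xi(x)\in\cK_{i-1}\text{ for all }x\in L\qquad\text{and}\qquad\Big|\bigcap_{x\in L}\ext_i(\xi(x))\Big|<\beta N,
\]
where an empty intersection is $V$. We require that, for all such $W$ and $L$, at most a $\beta^{b+1}$-proportion of the maps are dangerous. It suffices to consider $W=[b]$, which leaves at most $M$ sets $L$.

Choose $b+2$ vertices of $V$ independently and uniformly, and let $\cK_{i-1}$ consist of those $x$ for which $\ext_i(x)$ contains all of them. By convexity, the expected density of $\cK_{i-1}$ is at least $2\alpha_{i-1}$. Its density is thus at least $\alpha_{i-1}$ with probability at least $\alpha_{i-1}\ge\alpha_0$. A given map is dangerous for a given $L$ with probability at most $\beta^{b+2}$. By Markov's inequality, our requirement fails with probability at most $M\beta<\alpha_0$. Hence a suitable $\cK_{i-1}$ exists.

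\smallskip
\emph{Step 2: a random greedy map.}
For $u\in U_i$, let $L(u)$ be the set of initial segments $(u_1,\dots,u_{i-1})$ of edges containing $u$. Let $W(u)$ be the set of vertices in these segments, so $|W(u)|\le b$. Put $\zeta=\beta/(2b)$. A map defined on $W'\subseteq W(u)$ is \emph{safe for $u$} if the proportion of its extensions to $W(u)$ that are dangerous for $L(u)$ is less than $\zeta^{|W(u)\setminus W'|}$. The empty map is safe because $\beta^{b+1}<\zeta^b$. A safe map on all of $W(u)$ is not dangerous. When a safe map is extended to one more vertex, at most $\zeta N$ choices of image make it unsafe.

Colour $V(H^*)$ with $b^2+1$ colours so that vertices at distance one or two have different colours. Give a vertex of $U_i$ with colour $j$ the rank $(i,j)$, and order the vertices lexicographically by rank, breaking ties arbitrarily. We choose the images $\phi(v)$ in this order, ignoring injectivity and maintaining two conditions:
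\begin{enumerate}[(i)]
\item if $(u_1,\dots,u_t)$ is an edge and $u_i$ has been mapped, then $(\phi(u_1),\dots,\phi(u_i))\in\cK_i$;
\item for each $u$, the restriction of the current map to $W(u)$ is safe for $u$.
\end{enumerate}
When we reach $v$, all of $W(v)$ has been mapped. By~(i) and~(ii), at least $\beta N$ images of $v$ preserve~(i). Since $v\in W(u)$ for at most $b$ vertices $u$, at most $b\zeta N=\beta N/2$ images violate~(ii). We choose $\phi(v)$ uniformly from the set $X_v$ of images that preserve both conditions. Thus $|X_v|\ge\beta N/2$.

The set $X_v$ depends only on the images of the \emph{parents} of $v$, by which we mean the earlier vertices at distance at most two. For images of the parents that never occur in the process, set $X_v=V$. Parents have strictly smaller rank, so all descendants of $v$ lie within distance $\rho:=2t(b^2+1)$ of $v$.

\smallskip
\emph{Step 3: injectivity.}
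Let $c_0=\beta/(4b)$, so that $v(H^*)\le\beta N/4$. Given $T\subseteq V(H^*)$, let $T^*$ consist of $T$ and all its descendants. Then $T^*\subseteq B_\rho(T)$ and $|T^*|\le b^\rho|T|$. No vertex outside $T^*$ has a parent in $T^*$. Consequently, given an injective value of $\phi$ outside $T^*$, the images of the vertices $v\in T^*$ are distributed as if chosen in order, each uniformly from $X_v$.

Under this conditioning, $\phi|_T=\xi$ has probability at most $(2/(\beta N))^{|T|}$, while $\phi$ is injective with probability at least $2^{-|T^*|}$. Taking $T=V(H^*)$ shows that $\phi$ is injective with positive probability. Now condition $\phi$ on being injective. Given its values outside $T^*$, the probability that $\phi|_T=\xi$ is at most $(Q/N)^{|T|}$, where $Q=2^{b^\rho+1}/\beta$. Averaging over the values on $B_\rho(T)\setminus T^*$ gives~\eqref{eq:spread}.
\end{proof}

\section{Outline of the proof}\label{sec:outline}

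As in~\cite{AKMM,NS}, we place each colour class of a bad colouring in a container and take a union bound over fingerprints. By Lemma~\ref{lem:containers}, a random subgraph of a container fails to be universal with probability that is not too small. We need to deduce that a container has few cliques. In view of Lemma~\ref{lem:dense}, this is achieved by the following inequality.

\begin{theorem}[A Janson-type inequality for large hypergraphs]\label{thm:janson}
For all $k\ge2$, $\Delta\ge1$, $Q\ge1$ and $\rho\ge0$, there is $\kappa\in(0,1)$ such that the following holds. Let $H$ be an $n$-vertex $k$-graph with at least one edge and maximum degree at most $\Delta$. Suppose that $H$ has a $(Q,\rho)$-locally spread embedding in an $N$-vertex $k$-graph $\Gamma$. For $0<p\le1$, let
\[
\mu:=\min\big\{(\kappa N)^{v(J)}p^{e(J)}:J\subseteq H\text{ connected},\ e(J)\ge1\big\}.
\]
Then
\[
\Pr[\Gamma_p\text{ contains no copy of }H]\le(4/p)^{2\Delta n}\exp(-\mu).
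\]
\end{theorem}

To prove this, we suppose that $H$-free graphs are too likely. From them we build a decreasing weight $w$, supported on $H$-free graphs, that typically changes little when one edge is added. For $F\subseteq E(H)$, let $Z_F$ be the normalised count of embeddings whose edges in $F$ are present in the random graph. We show that adding an edge to $F$ at most halves the $w$-weighted $L^2$-norm of $Z_F$. This is absurd, as $Z_{E(H)}$ vanishes on the support of $w$.

The step from $F$ to $F+a_0$ requires the image of $a_0$ to be well distributed, which is a second moment statement. The usual comparison of the second moment with the square of the first is of no use here, as it can lose a factor exponential in $n$. Instead we take two embeddings that agree on $a_0$ and expand only their overlap \emph{near} $a_0$. What remains is the norm of $Z_{F'}$ for a slightly smaller set $F'$, and the induction hypothesis controls this norm.

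Together with containers, Theorem~\ref{thm:janson} gives the following statement, which applies to an arbitrary host.

\begin{theorem}[Transference for targets of linear size]\label{thm:transfer}
For all integers $t\ge k\ge2$ and $\Delta,r\ge1$ and every $\alpha\in(0,1)$, there are $c,C>0$ such that the following holds for large $N$. Let $\Gamma$ be an $N$-vertex $k$-graph, let $m>0$ and let $C\hat p_k(N,m)\le p\le1$. Let $\cF$ be the family of strongly $t$-colourable members of $\cH_k(cN,\Delta,m)$. Then, with probability at least $1-\exp(-cpN^k)$, the random $k$-graph $\Gamma_p$ has the following property.

Whenever $G_1,\dots,G_r\subseteq\Gamma_p$ and no $G_i$ is universal for $\cF$, there are $\Gamma_1,\dots,\Gamma_r\subseteq\Gamma$ with $G_i\subseteq\Gamma_i$, each containing fewer than $\alpha N^t$ copies of $K_t^{(k)}$, such that
\[
e(G_1\cup\dots\cup G_r)\le p\,e(\Gamma_1\cup\dots\cup\Gamma_r)+\alpha pN^k.
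\]
\end{theorem}

\section{Proof}\label{sec:proof}

In Sections~\ref{sec:weight}--\ref{sec:step} we prove Theorem~\ref{thm:janson}. Let $H$, $\Gamma$ and $p$ be as in its statement, and let $\phi$ be the locally spread embedding. Set
\[
D=(k\Delta)^{\rho+1},\qquad\kappa=Q^{-1}\big(18\cdot4^Dk!\,\Delta\big)^{-\Delta},\qquad q=p/2,\qquad s=\mu/q.
\]
Let $P$ be the probability that $\Gamma_p$ is $H$-free, and suppose for a contradiction that $P>(4/p)^{2\Delta n}\exp(-\mu)$. Since $P\le1$ and $2e(H)\le\Delta n$, it follows that
\begin{equation}\label{eq:assumption}
\mu\ge n\qquad\text{and}\qquad P(\exp(\mu)-1)\ge(2/q)^{2e(H)}.
\end{equation}
Until the end of Section~\ref{sec:step}, $\bfg$ denotes the random $k$-graph $\Gamma_q$.

\subsection{A weight on $H$-free hypergraphs}\label{sec:weight}

\begin{lemma}\label{lem:weight}
There is a non-negative function $w$ on the spanning subgraphs of $\Gamma$ with the following properties.
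\begin{enumerate}[(a)]
\item $w$ is decreasing, and $w(G)=0$ if $G$ contains a copy of $H$.
\item $\sum_{f\in\Gamma}\big(w(G)-w(G+f)\big)\le s\,w(G)+1$ for every $G$.
\item $s\,\EE w(\bfg)\ge(2/q)^{2e(H)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\ge0$, let $R_x$ be a random subgraph of $\Gamma$ with edge probability $1-\exp(-x)$. Define
\[
u_x(G)=\Pr[G\cup R_x\text{ is $H$-free}]\qquad\text{and}\qquad w(G)=\int_0^q\exp(sx)u_x(G)\,dx.
\]
Property~(a) is clear. The union of independent copies of $R_x$ and $R_h$ is distributed as $R_{x+h}$, so $u_{x+h}(G)=\EE u_x(G\cup R_h)$. Letting $h\to0$ gives
\[
\frac{d}{dx}u_x(G)=\sum_{f\in\Gamma}\big(u_x(G+f)-u_x(G)\big).
\]
Integration by parts now shows that the sum in~(b) equals
\[
-\int_0^q\exp(sx)\frac{d}{dx}u_x(G)\,dx=u_0(G)-\exp(sq)u_q(G)+s\,w(G)\le1+s\,w(G).
\]
Finally, for $x\le q$, the union of $\bfg$ and an independent $R_x$ has edge probability at most $2q=p$. Thus $\EE u_x(\bfg)\ge P$, and $s\,\EE w(\bfg)\ge P(\exp(sq)-1)$. As $sq=\mu$, property~(c) follows from~\eqref{eq:assumption}.
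\end{proof}

For real functions $X$ and $Y$ on the spanning subgraphs of $\Gamma$, put
\[
\langle X,Y\rangle=\EE[w(\bfg)X(\bfg)Y(\bfg)]\qquad\text{and}\qquad\|X\|=\langle X,X\rangle^{1/2}.
\]
For $L\subseteq\Gamma$, let $\omega(L)=\EE\big[w(\bfg)\one[L\subseteq\bfg]\big]$. If $L$ and $L'$ are disjoint, then, since $w$ is decreasing,
\begin{equation}\label{eq:remove}
\omega(L\cup L')=q^{|L'|}\,\EE\big[w(\bfg\cup L')\one[L\subseteq\bfg]\big]\le q^{|L'|}\omega(L).
\end{equation}

\subsection{A local second moment estimate}

For $F\subseteq E(H)$, define
\[
Z_F(G)=q^{-|F|}\Pr_\phi[\phi(F)\subseteq G].
\]
This is an increasing function of $G$ with values in $[0,q^{-|F|}]$. Call $F$ \emph{good} if
\begin{equation}\label{eq:good}
\|Z_{F'}\|\le2^{|F\setminus F'|}\|Z_F\|\qquad\text{for every }F'\subseteq F.
\end{equation}
Given $F$ and an edge $a_0\in E(H)\setminus F$, we split $Z_F$ according to the image of $a_0$. That is, $Z_F=\sum_{f\in\Gamma}Y_f$, where
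\[
Y_f(G)=q^{-|F|}\Pr_\phi[\phi(F)\subseteq G\text{ and }\phi(a_0)=f].
\]

\begin{lemma}\label{lem:second}
If $F$ is good, then $\sum_{f\in\Gamma}\|Y_f\|^2\le\|Z_F\|^2/(8s)$.
\end{lemma}

\begin{proof}
Let $\psi$ be an independent copy of $\phi$. Then
\begin{equation}\label{eq:pairs}
\sum_f\|Y_f\|^2=q^{-2|F|}\,\EE_{\phi,\psi}\Big[\one[\phi(a_0)=\psi(a_0)]\;\omega\big(\phi(F)\cup\psi(F)\big)\Big].
\end{equation}
Call two edges $a,a'$ of $H$ \emph{close} if $a'$ meets $B_\rho(a)$. This relation is symmetric, and each edge is close to at most $D$ edges, itself included. A \emph{cluster} is a set $A\subseteq F+a_0$ that contains $a_0$ and is connected under this relation. There are at most $2^{Dj}$ clusters of size $j$, since we can explore a cluster from $a_0$, recording for each of its edges which close edges belong to it. For a cluster $A$, let $F_A$ be the set of edges of $F$ that are close to no edge of $A$. Then $|F\setminus F_A|\le D|A|$, and the edges of $F_A$ avoid $B_\rho(V(A))$.

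Suppose that $\phi(a_0)=\psi(a_0)$. Call $a\in F+a_0$ \emph{shared} if $\phi(a)\in\psi(F+a_0)$, and let $A=A(\phi,\psi)$ be the largest cluster consisting of shared edges. As $\phi$ is injective, the edges of $A\setminus\{a_0\}$ are mapped into $\psi(F)$. By maximality, no edge of $F\setminus(F_A\cup A)$ is shared. The images of these $|F|-|F_A|-|A|+1$ edges are therefore distinct and lie outside $\phi(F_A)\cup\psi(F)$. By~\eqref{eq:remove},
\begin{equation}\label{eq:cut}
q^{-|F|}\,\omega\big(\phi(F)\cup\psi(F)\big)\le q^{1-|A|}\cdot q^{-|F_A|}\,\omega\big(\phi(F_A)\cup\psi(F)\big).
\end{equation}

Now fix a cluster $A$. The right-hand side of~\eqref{eq:cut} depends on $\phi$ only through its values outside $B_\rho(V(A))$. We condition on these values and on $\psi$, and bound the probability that $\phi(a_0)=\psi(a_0)$ and $A(\phi,\psi)=A$.

Let $J_0,\dots,J_h$ be the connected components of the $k$-graph $(V(A),A)$, with $a_0\in J_0$. On the event in question, $\phi|_{V(A)}$ embeds $A$ in $\psi(H)$ and maps $a_0$ onto $\psi(a_0)$. There are at most $(k!\,\Delta)^{|A|}n^h$ such maps. To see this, list the edges of each component so that each edge after the first meets an earlier one, starting $J_0$ with $a_0$. There are $k!$ ways to map $a_0$, at most $k!\,\Delta n$ ways to map the first edge of any other component, and at most $k!\,\Delta$ ways to map each remaining edge. By~\eqref{eq:spread}, our conditional probability is at most $(k!\,\Delta)^{|A|}n^h(Q/N)^{v(A)}$.

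Combining this with~\eqref{eq:pairs} and~\eqref{eq:cut}, we obtain
\begin{equation}\label{eq:sum}
\sum_f\|Y_f\|^2\le\sum_Aq^{1-|A|}(k!\,\Delta)^{|A|}n^h(Q/N)^{v(A)}\,\langle Z_{F_A},Z_F\rangle,
\end{equation}
where $h$ depends on the cluster $A$. Apply the definition of $\mu$ to each $J_i$, and use $n\le\mu$ and $v(A)\ge|A|/\Delta$. This gives
\[
q^{-|A|}n^h(Q/N)^{v(A)}\le2^{|A|}(Q\kappa)^{v(A)}\frac{n^h}{\mu^{h+1}}\le\frac1\mu\big(2(Q\kappa)^{1/\Delta}\big)^{|A|}.
\]
As $F$ is good, the Cauchy--Schwarz inequality gives $\langle Z_{F_A},Z_F\rangle\le2^{D|A|}\|Z_F\|^2$. By our choice of $\kappa$, the right-hand side of~\eqref{eq:sum} is therefore at most
\[
\frac q\mu\|Z_F\|^2\sum_{j\ge1}\big(2\cdot4^Dk!\,\Delta\,(Q\kappa)^{1/\Delta}\big)^j=\frac1s\|Z_F\|^2\sum_{j\ge1}9^{-j}=\frac{\|Z_F\|^2}{8s}.\qedhere
\]
\end{proof}

\subsection{Adding one edge}\label{sec:step}

\begin{lemma}\label{lem:step}
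If $F$ is good and $a_0\in E(H)\setminus F$, then $\|Z_{F+a_0}\|\ge\|Z_F\|/2$.
\end{lemma}

\begin{proof}
Since $Z_\emptyset=1$, taking $F'=\emptyset$ in~\eqref{eq:good} and using Lemma~\ref{lem:weight}(c) gives
\begin{equation}\label{eq:large}
s\|Z_F\|^2\ge4^{-e(H)}s\,\EE w(\bfg)\ge q^{-2e(H)}\ge\max_GZ_F(G)^2.
\end{equation}
In particular, $\|Z_F\|>0$.

Write $d_f(G)=w(G)-w(G+f)$, so that $0\le d_f\le w$. We have $Z_{F+a_0}(G)=q^{-1}\sum_f\one[f\in G]Y_f(G)$. The function $Y_f$ does not depend on whether $f$ is present, because $\phi(a_0)\notin\phi(F)$. Also, $\bfg$ conditioned on containing $f$ is distributed as $\bfg+f$. Since $Z_F$ is increasing,
\begin{align*}
\langle Z_{F+a_0},Z_F\rangle&=\sum_f\EE\big[w(\bfg+f)Y_f(\bfg)Z_F(\bfg+f)\big]\\
&\ge\sum_f\EE\big[w(\bfg+f)Y_f(\bfg)Z_F(\bfg)\big]=\|Z_F\|^2-\EE\Big[\sum_fd_fY_fZ_F\Big],
\end{align*}
where functions without an argument are evaluated at $\bfg$. By the Cauchy--Schwarz inequality,
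\[
\Big(\EE\Big[\sum_fd_fY_fZ_F\Big]\Big)^2\le\EE\Big[Z_F^2\sum_fd_f\Big]\cdot\EE\Big[\sum_fd_fY_f^2\Big].
\]
By Lemma~\ref{lem:weight}(b) and~\eqref{eq:large}, the first factor is at most $s\|Z_F\|^2+\EE Z_F^2\le2s\|Z_F\|^2$. By $d_f\le w$ and Lemma~\ref{lem:second}, the second is at most $\|Z_F\|^2/(8s)$. Hence
\[
\|Z_{F+a_0}\|\,\|Z_F\|\ge\langle Z_{F+a_0},Z_F\rangle\ge\tfrac12\|Z_F\|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:janson}]
We claim that every $F\subseteq E(H)$ is good. Suppose that all proper subsets of $F$ are good. Given $F'\subseteq F$, add the edges of $F\setminus F'$ one at a time and apply Lemma~\ref{lem:step} at each step. This gives~\eqref{eq:good}, and the claim follows by induction.

In particular, $\|Z_{E(H)}\|\ge2^{-e(H)}\|Z_\emptyset\|>0$. However, if $Z_{E(H)}(G)>0$, then $G$ contains a copy of $H$, and so $w(G)=0$. Thus $\|Z_{E(H)}\|=0$, a contradiction.
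\end{proof}

\subsection{Proof of Theorem~\ref{thm:transfer}}

Let $c_0$, $Q$ and $\rho$ be given by Lemma~\ref{lem:dense}, and let $\kappa$ be given by Theorem~\ref{thm:janson}. Set $\eta=\kappa^k/5$ and $c=\min\{c_0,\alpha^2/20\}$. Choose $L\ge2$ so large that $\theta:=2r/(\eta L)$ satisfies
\[
\theta\le\alpha/2\qquad\text{and}\qquad\theta\log(3\cdot2^r/\theta)\le\alpha^2/20.
\]
Finally, let $C\ge L\kappa^{-k}$ be large and put $q=p/L$. Apply Lemma~\ref{lem:containers} with $\Omega=E(\Gamma)$, taking $\cD$ to be the family of spanning subgraphs of $\Gamma$ that are not universal for $\cF$.

We first show that each container $\Lambda=\Lambda(S)$ has fewer than $\alpha N^t$ copies of $K_t^{(k)}$. Suppose not. By Lemma~\ref{lem:dense}, each $H\in\cF$ has a $(Q,\rho)$-locally spread embedding in $\Lambda$. For a connected $J\subseteq H$ with at least one edge, connectivity and~\eqref{eq:density} give
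\[
(e(J)-1)/m\le v(J)-k\le k(e(J)-1).
\]
Consequently,
\[
(\kappa N)^{v(J)-k}q^{e(J)-1}\ge\big(\kappa^kN^{1/m}q\big)^{e(J)-1}\ge1.
\]
So Theorem~\ref{thm:janson} applies to $\Lambda_q$ with $\mu=\kappa^kqN^k$, whenever $H$ has an edge.

Up to isomorphism, $\cF$ has $\exp(O(N\log N))$ members. Also $(4/q)^{2\Delta N}=\exp(O(N\log N))$, since $q\ge N^{1-k}$. In both bounds, the implied constant depends only on $k$ and $\Delta$. As $qN^k\ge(C/L)N\log N$ and $C$ is large, a union bound gives
\[
\Pr[\Lambda_q\in\cD]\le\exp(-\kappa^kqN^k/2)<\exp(-2\eta q|\Omega|).
\]
This contradicts Lemma~\ref{lem:containers}(b).

Now consider a tuple $(S_1,\dots,S_r)$ of sets in the image of $\sigma$. Put $S=\bigcup_iS_i$ and $\Lambda^*=\bigcup_i\Lambda(S_i)$. Then $|S|\le T:=\theta pN^k$. Call the tuple \emph{bad} if
\[
S\subseteq\Gamma_p\qquad\text{and}\qquad|\Gamma_p\cap(\Lambda^*\setminus S)|>p|\Lambda^*|+\alpha pN^k/2.
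\]
These two events are independent. By~\eqref{eq:chernoff}, the tuple is bad with probability at most $p^{|S|}\exp(-\alpha^2pN^k/10)$. At most $(2^rN^k)^j/j!$ tuples have $|S|=j$, and
\[
\sum_{j\le T}\frac{(2^rpN^k)^j}{j!}\le\Big(\frac{2^r}\theta\Big)^T\sum_{j\ge0}\frac{T^j}{j!}\le\Big(\frac{3\cdot2^r}\theta\Big)^T\le\exp(\alpha^2pN^k/20).
\]
Hence, with probability at least $1-\exp(-cpN^k)$, no tuple is bad.

Suppose that this happens, and let $G_1,\dots,G_r\subseteq\Gamma_p$ lie in $\cD$. Take $S_i=\sigma(G_i)$ and $\Gamma_i=\Lambda(S_i)$. Then $S\subseteq\bigcup_iG_i\subseteq\Gamma_p\cap\Lambda^*$, and therefore
\[
e\Big(\bigcup_iG_i\Big)\le|S|+p|\Lambda^*|+\alpha pN^k/2\le p|\Lambda^*|+\alpha pN^k.
\]
This completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:hyper}}

For~(a), put $t'=(k-1)\Delta+1$. Every $k$-graph of maximum degree at most $\Delta$ is strongly $t'$-colourable. By Ramsey's theorem, there is $R$ with $K_R^{(k)}\to(K_{t'}^{(k)})_r$. We prove~(a) for $\Gamma_p$, where $\Gamma$ is any $N$-vertex $k$-graph with at least $\beta N^R$ copies of $K_R^{(k)}$ and $\beta>0$ is fixed. This covers the complete $k$-graph. It also covers the locally dense graphs considered in~\cite{AKMM}, by~\cite[Lemma~2]{RR95}.

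Apply Theorem~\ref{thm:transfer} with $t'$ in place of $t$ and with $\alpha=\beta/(4r)$. By~\eqref{eq:chernoff}, a.a.s.\ $e(\Gamma_p)\ge p\,e(\Gamma)-\alpha pN^k$. Suppose that a colouring of $\Gamma_p$ has colour classes $G_1,\dots,G_r$, none of them universal. Then $\Gamma_1\cup\dots\cup\Gamma_r$ misses at most $2\alpha N^k$ edges of $\Gamma$, so it contains at least $(\beta-2\alpha)N^R\ge\beta N^R/2$ copies of $K_R^{(k)}$. Each of these contains a copy of $K_{t'}^{(k)}$ lying in a single $\Gamma_i$, and each such copy arises at most $N^{R-t'}$ times. Some $\Gamma_i$ thus has at least $\beta N^{t'}/(2r)>\alpha N^{t'}$ copies of $K_{t'}^{(k)}$, a contradiction.

For~(b), we use the supersaturation theorem of Erd\H{o}s and Simonovits~\cite{ES}. It gives $\alpha>0$ such that, for large $N$, every $N$-vertex $k$-graph with at least $(\pi_k(t)+\gamma/2)\binom Nk$ edges contains at least $\alpha N^t$ copies of $K_t^{(k)}$. We may assume that $\alpha N^k\le(\gamma/2)\binom Nk$. Apply Theorem~\ref{thm:transfer} with $r=1$ and $\Gamma=K_N^{(k)}$. A subgraph $G_1$ that misses a strongly $t$-colourable member of $\cH_k(cN,\Delta,m)$ then satisfies
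\[
e(G_1)\le p\,e(\Gamma_1)+\alpha pN^k<(\pi_k(t)+\gamma)p\binom Nk,
\]
as required.\qed

\section{Applications}\label{sec:apps}

\subsection{Sparse partition universal graphs}

The $2$-density of a graph of maximum degree $\Delta$ can exceed $\Delta/2+\eps$ only because of subgraphs of bounded size. We hide these subgraphs inside the edges of a hypergraph.

\begin{lemma}\label{lem:blocks}
Let $\Delta\ge2$ and $\eps>0$, and put $m=\Delta/2+\eps$. There is $k\ge3$ such that the following holds, where $1/m'=k-2+1/m$. For every $H\in\cH(n,\Delta)$, there is a $k$-partite $H'\in\cH_k(k\Delta n,\Delta,m')$ with $V(H)\subseteq V(H')$ such that each edge of $H$ is contained in an edge of $H'$.
\end{lemma}

\begin{proof}
Call a non-empty set $B\subseteq E(H)$ a \emph{block} if $|B|-1\ge m(v(B)-2)$. Single edges are blocks. Since $|B|\le\Delta v(B)/2$, every block has at most $\ell:=\lceil2m/\eps\rceil$ vertices. Partition $E(H)$ into as few blocks as possible.

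Suppose that $j\ge2$ blocks $B_1,\dots,B_j$ of the partition together cover $v$ vertices. Their union is not a block, so
\begin{equation}\label{eq:blocks}
m(v-2)>\sum_i|B_i|-1\ge j-1+m\sum_i(v(B_i)-2).
\end{equation}

Let $k=\Delta\ell$. Each vertex lies in at most $\Delta$ blocks of the partition, and so shares one with fewer than $k$ other vertices. We can therefore $k$-colour $V(H)$ with no colour repeated in any of these blocks. For each block $B$ of the partition, form an edge of $H'$ from $V(B)$ and $k-v(B)$ new vertices of degree one that carry the missing colours.

Then $H'$ is $k$-partite, has maximum degree at most $\Delta$ and has at most $k\Delta n$ vertices. The edges formed from $B_1,\dots,B_j$ cover $v'=v+\sum_i(k-v(B_i))$ vertices. By~\eqref{eq:blocks},
\[
v'-k=(j-1)(k-2)+(v-2)-\sum_i(v(B_i)-2)\ge\frac{j-1}{m'}.
\]
This gives~\eqref{eq:density} for $H'$ and $m'$.
\end{proof}

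\begin{proof}[Proof of Theorem~\ref{thm:size}]
We may assume that $n$ is large. Let $m$, $k$ and $m'$ be as in Lemma~\ref{lem:blocks}, and fix $R$ with $K_R\to(K_k)_r$. Put $\alpha=\big(8r\binom Rkk^k\big)^{-1}$. Let $c$ and $C$ be given by Theorem~\ref{thm:transfer} for $t=k$, this $\alpha$, and a single subgraph $G_1$. Set
\[
M=\lceil\Delta n/c\rceil,\qquad N=kM,\qquad p=CM^{-1/m'}.
\]
Since $m>1$, we have $p\ge C\hat p_k(N,m')$. Moreover, $p\to0$ and $pM^k=CM^{2-1/m}$.

Take disjoint sets $V_1,\dots,V_R$ of size $M$. Let $\cG$ contain each tuple in $V_1\times\dots\times V_R$ independently with probability $q$, where $1-(1-q)^{M^{R-k}}=p$. Then $qM^{R-k}=(1+o(1))p$. For a $k$-set $I\subseteq[R]$, let $\cG_I$ be the projection of $\cG$ to the coordinates in $I$. It is distributed as $\Gamma_p$, where $\Gamma$ is a complete $k$-partite $k$-graph on $N$ vertices.

The following three statements hold a.a.s., by Chernoff's inequality, Markov's inequality and Theorem~\ref{thm:transfer}, respectively.
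\begin{enumerate}[(i)]
\item $|\cG|=(1+o(1))pM^k$.
\item Only $o(pM^k)$ pairs of tuples in $\cG$ have the same projection for some $I$. (The expected number of such pairs is $O(p^2M^k)$.)
\item For each $I$, every subgraph of $\cG_I$ with at least $2\alpha pN^k$ edges contains all $k$-partite members of $\cH_k(k\Delta n,\Delta,m')$.
\end{enumerate}
Fix such a $\cG$, and let $G$ be the graph obtained by placing a clique on each of its tuples. Then $G$ has $O(n)$ vertices and $O(n^{2-1/m})$ edges, and $1/m\ge2/\Delta-\eps$.

Consider an $r$-colouring of $G$. By~(i) and~(ii), we can find at least $pM^k/2$ tuples of $\cG$ on which every projection is injective. Each of them contains a monochromatic $K_k$. By the pigeonhole principle, there are a set $I$ and a colour such that at least
\[
\frac{pM^k}{2r\binom Rk}=4\alpha pN^k
\]
edges of $\cG_I$ span cliques of that colour. By~(iii), these edges contain a copy of $H'$ for every $H\in\cH(n,\Delta)$. The chosen colour class therefore contains every such $H$.
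\end{proof}

\subsection{Almost spanning universality}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Let $\cF$ be the family of $K_{\Delta+1}$-free members of $\cH((1-\eps)N,\Delta)$. Every subgraph $J$ of a member of $\cF$ satisfies
\[
e(J)\le\frac{\Delta(\Delta+2)}{2(\Delta+1)}\,(v(J)-1).
\]
Indeed, use $e(J)\le\binom{v(J)}2$ if $v(J)\le\Delta$, use $e(J)\le\binom{\Delta+1}2-1$ if $v(J)=\Delta+1$, and use $e(J)\le\Delta v(J)/2$ otherwise.

Apply Theorem~\ref{thm:janson} to a uniformly random embedding in $K_N$, and put $\delta=(\Delta+1)^{-2}$. As $p\ge N^{-2/(\Delta+1)}$, for $v(J)\ge2$ and large $N$ we have
\[
(\kappa N)^{v(J)}p^{e(J)}\ge\kappa N\,(\kappa N^\delta)^{v(J)-1}\ge\kappa^2N^{1+\delta}.
\]
A union bound over the $\exp(O(N\log N))$ members of $\cF$ shows that $\bfg(N,p)$ is a.a.s.\ universal for $\cF$.

Next apply Theorem~\ref{thm:janson} with $H=K_{\Delta+1}$, inside a fixed set of $\eps N$ vertices. Every non-empty $J\subseteq K_{\Delta+1}$ has $e(J)\le(\Delta+1)(v(J)-1)/2$, so $\mu\ge(\kappa'\eps)^{\Delta+1}CN$ for some $\kappa'=\kappa'(\Delta)>0$. For large $C$, a union bound over at most $2^N$ sets shows that a.a.s.\ every set of $\eps N$ vertices contains a copy of $K_{\Delta+1}$.

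Finally, any $H\in\cH((1-\eps)N,\Delta)$ is the vertex-disjoint union of a member of $\cF$ and some copies of $K_{\Delta+1}$. We embed the member of $\cF$ first. We then embed the cliques one at a time among the unused vertices, of which there are always at least $\eps N$.
\end{proof}

\end{document}
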